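\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tl}{tl}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\cro}{cr}
\newcommand{\bG}{\mathbf G}
\newcommand{\bB}{\mathbf B}
\newcommand{\bP}{\mathbf P}
\newcommand{\bH}{\mathbf H}
\newcommand{\ve}{\varepsilon}
\newcommand{\ol}{\overline}

\begin{document}

\title{On Degenerations in the Cluster Category of a Marked Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Br\"ustle and Zhang parametrized the objects in the cluster category of an unpunctured marked surface by curves. We strengthen this parametrization to an isomorphism of partially ordered sets: multicurves stratify the module varieties of the Jacobian algebra of any triangulation, and the closure order of the strata is given by smoothing crossings. The result holds for all string algebras, and it determines the orbit closure of every direct sum of string modules. We also show that, for every surface other than the disc and the annulus, inequalities between dimensions of Hom-spaces do not imply a degeneration, even after adding a common direct summand.
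\end{abstract}
\maketitle

\section{Introduction}

Let $(S,M)$ be a marked surface without punctures, and let $\mathcal C_{(S,M)}$ be its cluster category over an algebraically closed field $k$. By the main theorem of Br\"ustle and Zhang \cite[Theorem 1.1]{BZ}, an indecomposable object of $\mathcal C_{(S,M)}$ is either a string object, given by a curve between marked points, or a band object, given by a closed curve and a parameter in $k^*$. This describes the objects as a set. They also vary in algebraic families. If $\Gamma$ is a triangulation with Jacobian algebra $J$, the objects without summands in $\Gamma$ correspond to the $J$-modules, and those of dimension vector $d$ are the orbits in an affine variety $\rep(J,d)$. We show here that the curves also determine how the families of objects lie in each other's closure.

A \emph{multicurve} $\gamma$ is a finite multiset of string objects not in $\Gamma$ and of primitive closed curves. Its dimension vector records its intersection numbers with the internal arcs of $\Gamma$. Each module has a multicurve, a band object on the $n$-th power of a primitive curve $b$ being counted as $n$ copies of $b$. Let $Z_\gamma\subseteq\rep(J,d)$ be the set of modules with multicurve $\gamma$.

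A \emph{diagram} of $\gamma$ is a drawing of $\gamma$ which meets each internal arc $v$ in $d_v$ distinct points and is straight in each triangle. Each of its segments joins two sides of a triangle, or a side and the opposite vertex. It is \emph{minimal} if no diagram of $\gamma$ has fewer crossings. To \emph{smooth} a crossing is to replace two crossing segments by two non-crossing ones with the same four endpoints. A segment joining two vertices is then discarded, and the move is allowed when all other segments are again of the two kinds above. We say that a diagram can be smoothed to another if a sequence of such moves, possibly empty, leads from the first to the second.

\begin{thm}\label{main}
For every triangulation of $(S,M)$ and every $d$, the sets $Z_\gamma$ partition $\rep(J,d)$ into irreducible locally closed subsets. For multicurves $\gamma,\delta$ of dimension vector $d$, the following are equivalent:
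\begin{itemize}
\item[(1)] $Z_\delta$ meets $\ol{Z_\gamma}$.
\item[(2)] $Z_\delta\subseteq\ol{Z_\gamma}$.
\item[(3)] Every diagram of $\delta$ can be smoothed to a diagram of $\gamma$.
\item[(4)] Some minimal diagram of $\delta$ can be smoothed to a diagram of $\gamma$.
\end{itemize}
With diagrams defined as in Section 2, the same holds for every string algebra.
\end{thm}

Thus one picture of an object displays all the multicurves into which it deforms. Recall that a module $L$ \emph{degenerates} to $N$ if $N$ lies in the closure of its orbit. When $\gamma$ has no closed component, $Z_\gamma$ is one orbit. Moreover, the middle term of a short exact sequence degenerates to the sum of the end terms. We therefore obtain:

\begin{cor}\label{cor}
Let $N$ be a module over $J$, or over any string algebra, and let $z$ be a minimal diagram of its multicurve.
\begin{itemize}
\item[(1)] A direct sum $L$ of string modules degenerates to $N$ if and only if $z$ can be smoothed to a diagram of the multicurve of $L$. This does not depend on $k$ or on the band parameters of $N$.
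\item[(2)] If $N=N'\oplus N''$ and $0\to N'\to E\to N''\to0$ is any exact sequence, then $z$ can be smoothed to a diagram of the multicurve of $E$.
\end{itemize}
\end{cor}

If $L$ has band summands, Theorem \ref{main} describes the closure of the family obtained by varying their parameters. For the orbit of $L$ alone it gives only a necessary condition, see Example \ref{kronecker}.

One might hope for a numerical criterion. A degeneration from $L$ to $N$ implies $\dim\Hom(L,X)\le\dim\Hom(N,X)$ for all $X$. For modules of equal dimension vector, the converse holds over representation-finite algebras \cite{Z1} and tame quivers \cite{Bo}, hence for the disc and for acyclic triangulations of the annulus. On every other surface it fails in a strong sense.

\begin{thm}\label{hom}
Suppose that $S$ is neither a disc nor an annulus, and let $\Gamma$ be any triangulation. There are direct sums $L,N$ of string modules over $J$, with the same dimension vector, such that $\dim\Hom(L,X)\le\dim\Hom(N,X)$ for all $X$, but $L\oplus U$ does not degenerate to $N\oplus U$ for any module $U$.
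\end{thm}

In Carlson's example \cite{R} the Hom-inequalities hold without a degeneration, but one appears after adding a summand. Whether this always happens is a question going back to \cite{R}, see \cite{Sm}. Theorem \ref{hom} gives a negative answer.

The parametrization of \cite{BZ} was extended to punctured surfaces with boundary in \cite{QZ,AP}. Extensions belonging to a single crossing were computed in \cite{CS}, and the generic modules of the components of $\rep(J,d)$ were studied in \cite{GLS}. The closest earlier work known to us is that of Marquardt \cite{Ma}. It considers families of strings and bands over gentle algebras and gives a necessary condition of Hom type for a degeneration, as well as sufficient conditions in terms of elementary moves.

Our proof uses the classification of modules as an input. Its first half adapts the method of B\'edard, Lusztig and He for $G$-stable pieces \cite{L,H}, see also \cite{PWZ}. Those works correspond to the case where the ranks of the arrows are fixed and all strings can be oriented coherently. We replace the orientation by an induction on the distance at which two strands diverge, an idea also used in \cite{HRW}. The passage from there to crossings on $S$ uses the degeneration of the diagonal of a flag variety \cite{Br}.

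Section 2 identifies diagrams with orbits of a Borel subgroup, and Section 3 compares these orbits with the sets $Z_\gamma$. Theorem \ref{main} is proved in Section 4 and Theorem \ref{hom} in Section 5.

\section{Curves and diagrams}

In this section we define diagrams for an arbitrary string algebra and show that smoothing is the closure order on a set of orbits. Modules over string algebras are finite-dimensional, and paths are composed from right to left.

\subsection{String algebras}
Let $A=kQ/I$ be a string algebra. Give each vertex $v$ two \emph{sides} $v^+$ and $v^-$. The sign functions of \cite{BR} attach to each arrow $\alpha$ a side $\tl(\alpha)$ of its starting vertex and a side $\hd(\alpha)$ of its ending vertex, so that the maps $\tl$ and $\hd$ are injective and $\beta\alpha\in I$ whenever $\hd(\alpha)=\tl(\beta)$. Let $\Lambda$ be the quotient of $kQ$ by these paths $\beta\alpha$ alone. For $A=J$, the sides of an arc are its two adjacent triangles, and $\Lambda=J$.

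The strings of $\Lambda$ are the walks which pass through each vertex from one side to the other, and the bands are the primitive closed walks of this kind. They are taken up to inversion and rotation. By \cite{BR}, and by \cite[Theorems 1.1 and 1.2]{CB} if $\Lambda$ is infinite-dimensional, every module is uniquely a direct sum of string modules and of one module $M(b,V_b)$ for each band $b$. Here $V_b$ is a $k[T,T^{-1}]$-module, zero for almost all $b$. It is placed at every point of $b$, with $T$ acting along one edge and the identity along the others. The \emph{multicurve} of the module consists of its strings and of $\dim V_b$ copies of each $b$. For $J$ this is the notion of the introduction, by the dictionary of \cite{ABCP,BZ}.

The \emph{graph} of a multicurve is the disjoint union of the corresponding lines and cycles. Its points lie over vertices of $Q$ and its edges over arrows. The variety $\rep(A,d)$ is closed in $\rep(\Lambda,d)$, and it is the union of those $Z_\gamma$ whose walks avoid $I$. So it suffices to treat $\Lambda$. We fix $d$ until the end of Section 4.

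\subsection{Diagrams}
Put points $1,\dots,d_v$ on each side of $v$. A \emph{diagram} consists, for each arrow $\alpha$, of a set of \emph{chords}, each going from a point of $\tl(\alpha)$, its \emph{tail}, to a point of $\hd(\alpha)$, its \emph{head}. All tails and heads must be distinct points, and the other points are \emph{free}. The \emph{type} of a point is $0$ for a head, $1$ for a free point and $2$ for a tail. The other end of the chord at $p$ is written $p'$.

Two points $p<q$ on one side form a \emph{crossed} pair if the type of $p$ is smaller than that of $q$, or if they have the same type $0$ or $2$ and $p'<q'$. Let $\cro(z)$ be the number of crossed pairs of $z$, where in the second case $\{p,q\}$ and $\{p',q'\}$ count as one. We write $y\to z$ if $z$ arises from $y$ by one of the following moves:
\begin{itemize}
\item[(M1)] exchange the two points of a crossed pair;
\item[(M2)] join two free points, on $\tl(\alpha)$ and on $\hd(\alpha)$, by a new chord.
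\end{itemize}
Let $\le$ be the reflexive and transitive closure of $\to$.

Let $W=\prod_v\mathfrak S_{d_v}$, with longest element $w_0$ of length $\nu=\sum_v\binom{d_v}2$. The group $W\times W$ acts on diagrams, the first factor on the sides $v^+$ and the second on the sides $v^-$. We call $z$ a \emph{diagram of $\gamma$} if gluing point $i$ of $v^+$ to point $d_v+1-i$ of $v^-$, for all $v$ and $i$, gives the graph of $\gamma$. It is \emph{minimal} if it minimizes $\cro$ among these. We call $w$ a \emph{matrix form} of $\gamma$ if gluing points with equal numbers gives the graph of $\gamma$. If $w$ is one matrix form of $\gamma$, then
\begin{equation}\label{forms}
\text{its matrix forms are the $(u,u)w$, its diagrams the $(u,w_0u)w$, for $u\in W$.}
\end{equation}

For a surface, number the points around each triangle so that an arrow $\alpha$ cuts off the corner at the low end of $\tl(\alpha)$ and the high end of $\hd(\alpha)$. The sense of rotation is the same in all triangles, so the two numberings of an arc are opposite. Join each free point to the opposite vertex. Two segments starting on a common side cross exactly when their endpoints there form a crossed pair, and (M1) is their allowed smoothing. Segments from free points on different sides cross, and (M2) is their allowed smoothing. The only other crossings are between a segment ending at a vertex and a chord cutting off that vertex, and these have no allowed smoothing. The number of crossings of the last two kinds depends only on the multicurve. Hence our definitions agree with those of the introduction.

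\subsection{Borel orbits}
Let $G=\prod_vGL_{d_v}$, let $B$ be its upper triangular subgroup, and put $\bG=G\times G$ and $\bB=B\times B$. Regard each arrow $\alpha$ as a map between coordinate spaces attached to $\tl(\alpha)$ and $\hd(\alpha)$. Then $\bG$ acts on $\rep(\Lambda,d)$, and the diagonal $G$ acts by base change. A diagram $z$ gives a point $x_z$ made of partial permutation matrices. Put $O_z=\bB x_z$.

A simple reflection $s$ of $W\times W$ exchanges two adjacent points on one side. If both are free in $z$, put $s*z=s\circ z=z$. Otherwise they are crossed in exactly one of $z$ and $sz$. We call that diagram $s\circ z$ and the other one $s*z$. Let $\bP_s\supseteq\bB$ be the minimal parabolic subgroup of $s$. The next three statements are of a familiar kind, compare \cite{RS,BoR}.

\begin{lem}\label{orbits}
\begin{itemize}
\item[(1)] The variety $\rep(\Lambda,d)$ is the disjoint union of the $O_z$.
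\item[(2)] If $y\to z$, then $O_y\subseteq\ol{O_z}$. Hence $\le$ is a partial order.
\item[(3)] We have $\bP_sO_z=O_z\cup O_{sz}$ and $\bP_s\ol{O_z}=\ol{O_{s*z}}$.
\end{itemize}
\end{lem}

\begin{proof}
(1) A representation filters the space on each side by $K_0\subseteq K_1\subseteq K_2$: the image of the incoming arrow, the kernel of the outgoing arrow, and the whole space. A missing arrow is read as zero. The standard flag induces flags on the three factors. An arrow $\alpha$ identifies the top factor on $\tl(\alpha)$ with the bottom factor on $\hd(\alpha)$. Choose a basis of this space adapted to both flags, and adapted bases of the middle factors. Lift each vector of the $t$-th factor to $K_t$, as low in the standard flag as possible. These bases exhibit the representation as a point of some $O_z$. The diagram $z$ records relative positions of filtrations, so it is an invariant of the orbit.

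(2) For (M2), let the new matrix entry tend to zero. For (M1), let $\Sigma=SL_2$ act on the coordinates $p<q$. Write $\Sigma=B_\Sigma\cup B_\Sigma nU$, where $U=\{1+cE_{pq}\}$ and $n$ represents the transposition. If the types of $p$ and $q$ differ, then $U$ fixes $x_y$. If they agree, then $(1+cE_{pq})(1+cE_{p'q'})$ fixes $x_y$. In both cases $Ux_y\subseteq U'x_y$ for a subgroup $U'\subseteq\bB$ commuting with $\Sigma$. So the dense subset $B_\Sigma nU$ of $\Sigma$ moves $x_y$ into $\bB nx_y=O_z$.

(3) For adjacent points we have $\bP_s=\bB\Sigma$. The first equality follows from the computation in (2), applied to $y=s\circ z$; if both points are free, $\Sigma$ fixes $x_z$. The second follows because $\bP_s/\bB$ is complete.
\end{proof}

\begin{lem}\label{monotone}
The maps $z\mapsto s*z$ and $z\mapsto s\circ z$ preserve $\le$.
\end{lem}

\begin{proof}
Let $y\to z$. The reflection $s$ changes the relative order of only one pair of points. So the same move gives $sy\to sz$, unless it is (M1) at $\{p,q\}$ and $s$ exchanges $p,q$, or exchanges $p',q'$ when the types agree. In that case $z=sy$. Both alternatives give the claim.
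\end{proof}

For $g\in W\times W$ with reduced word $s_1\cdots s_l$, put $g*z=s_1*\cdots*s_l*z$, and define $g\circ z$ similarly. By Lemma \ref{monotone} these are the largest and the smallest of the diagrams $g'z$ with $g'\le g$ in the Bruhat order. So they do not depend on the word. The same lemma gives, one reflection at a time,
\begin{equation}\label{adjoint}
z\le g*w\iff g^{-1}\circ z\le w .
\end{equation}

\begin{prop}\label{closure}
We have $\ol{O_z}=\bigcup_{y\le z}O_y$.
\end{prop}

\begin{proof}
Let $O_y\subseteq\ol{O_z}$. We show $y\le z$ by induction on $z$. If $sz<z$ for some $s$, then $\ol{O_z}=\bP_s\ol{O_{sz}}$. By induction $y\le sz$ or $sy\le sz$, so $y\le s*y\le z$.

Otherwise the types weakly increase along each side of $z$, and the $r_\alpha$ chords of each arrow $\alpha$ preserve the order. For every point of $\ol{O_z}$, the matrix of $\alpha$ is then supported in the first $r_\alpha$ rows and last $r_\alpha$ columns, and this block is upper triangular. Consider the first diagonal entry of such a block which is zero in $x_y$. Its column is a free point of $y$. If its row is free too, apply (M2). If not, the row is joined to a later column, and we apply (M1) to the two columns. This fills the entry and keeps the blocks triangular. Repeating the step leads from $y$ to $z$.
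\end{proof}

\section{Flags and multicurves}

We now attach to each multicurve a distinguished matrix form, and compare it with every orbit $O_w$ meeting the corresponding set of modules.

\subsection{The sorted matrix form}
Let $p$ be a point over $v$ in the graph of $\gamma$, and let $\ve$ be a sign. Walk along the graph from $p$, leaving through the side $v^\ve$. Let $t^\ve_j(p)$ be the type of the $j$-th point of this walk on the side through which the walk would leave it, the first point being $p$. Once the value $1$ occurs the walk stops, and all later terms are set equal to $1$. The \emph{address} of $p$ is
\[
(t_1^+(p),\,t_1^-(p),\,t_2^+(p),\,t_2^-(p),\dots).
\]
A component of the graph has no symmetry. Indeed, bands are primitive, and a reflection would reverse an arrow or exchange the two sides of a vertex. So two points over $v$ have the same address only if they are corresponding points on copies of one string or band. Number these copies. Ordering the points over each vertex lexicographically by address, and then by copy, defines a matrix form $w_\gamma$. Put
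\[
C_\gamma=G\cdot\ol{O_{w_\gamma}} .
\]
This set is irreducible, and it is closed because $G/B$ is complete.

For any diagram $w$ we also put
\[
D(w)=\{z\mid z\le(u,w_0u)*w\text{ for some }u\in W\}.
\]
By \eqref{forms}, $D(w_\gamma)$ contains all diagrams of $\gamma$. We write $w'\preceq w$ if both $G\cdot\ol{O_{w'}}\subseteq G\cdot\ol{O_w}$ and $D(w')\subseteq D(w)$. This holds whenever $w'\le w$.

\begin{lem}\label{slide}
If $s$ is a simple reflection of $W$, then $(s,1)*w\preceq(1,s)*w\preceq(s,1)*w$.
\end{lem}

\begin{proof}
Since $(g,1)=(g,g)(1,g^{-1})$, we have $G\bP_{(s,1)}=G\bP_{(1,s)}$, and Lemma \ref{orbits}(3) shows that the two varieties agree. Next, group the elements of $W$ in pairs $u<us$, so that $w_0us<w_0u$. For either diagram, the larger of the two elements which such a pair contributes to the definition of $D$ is $(us,w_0u)*w$. So the two sets $D$ agree.
\end{proof}

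\subsection{Sorting a flag}

\begin{prop}\label{sort}
We have $Z_\delta\subseteq C_\delta$. If $O_w$ meets $Z_\delta$, then $w_\delta\preceq w$.
\end{prop}

\begin{proof}
Let $X\in Z_\delta$. A complete flag in $X_v$ for each side of each vertex $v$ determines a $\bB$-orbit, hence a diagram. We write $w(F)$ for this diagram when the same flag $F_v$ is used on both sides of each $v$. We must show that $w(F)=w_\delta$ for some $F$, and that $w_\delta\preceq w(F)$ for all $F$.

A decomposition into strings and bands grades each $X_v$ by addresses. An arrow maps each homogeneous part to zero or isomorphically onto a homogeneous part, and distinct parts have distinct non-zero images. For a sequence $c$ of length $n$, let $X_v^c$ be the sum of the parts whose address begins with $c$. Define $X_v^{\le c}$ and $X_v^{<c}$ by the lexicographic order on sequences of length $n$. Call $F$ \emph{$n$-sorted} if all these spaces $X_v^{\le c}$ are members of $F_v$.

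Suppose that $F$ is $n$-sorted for all $n$. Then $w(F)$ differs from $w_\delta$ only in the bijections between blocks of points with equal address, which are increasing in $w_\delta$. Any bijection is reached from the increasing one by moves (M1), so $w_\delta\le w(F)$. Equality holds if $F$ is built from one flag in the multiplicity space of each string and a $T$-stable flag in each $V_b$. This proves the first claim.

Every $F$ is $0$-sorted, and only finitely many addresses occur. So it remains to turn an $(n-1)$-sorted $F$ into an $n$-sorted one by steps $F\mapsto F'$ with $w(F')\preceq w(F)$.

Let $v$ be a vertex where $F$ is not $n$-sorted, and write $F_i$ for the members of $F_v$. Let $c_i$ be the least sequence of length $n$ such that $F_i\setminus F_{i-1}$ meets $X_v^{\le c_i}$. There is an $i$ with $c_i>c_{i+1}$. As $F$ is $(n-1)$-sorted, these two sequences have the same initial part $c$ of length $n-1$, and
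\[
X_v^{<c}\subseteq F_{i-1}\subseteq F_{i+1}\subseteq X_v^{\le c}.
\]
Write $c_{i+1}=c\tau$. Then:
\begin{itemize}
\item[(a)] some $\xi\in F_{i+1}\setminus F_i$ lies in $\bigoplus_{\tau'\le\tau}X_v^{c\tau'}$;
\item[(b)] every vector of $F_i\setminus F_{i-1}$ has a non-zero component in some $X_v^{c\tau'}$ with $\tau'>\tau$.
\end{itemize}
Let the $n$-th entry of an address be $t_m^\ve$. We claim that the pair $i,i+1$ on the side $v^\ve$ is not crossed in $w(F)$.

In the notation of Lemma \ref{orbits}, the type of $i$ is the least $t$ such that $F_i\setminus F_{i-1}$ meets $K_t$, and $K_t$ is the sum of the parts with $t_1^\ve\le t$. If $m=1$, then (a) and (b) show that $i+1$ has type at most $\tau$ and $i$ has type greater than $\tau$, as required.

Let $m>1$. Then $c$ prescribes the entry $t=t_1^\ve$, and $t\ne1$ since the entry $t^\ve_m$ takes two values. Both $i$ and $i+1$ have type $t$, by the displayed inclusions. Let $\alpha$ be the arrow of their chords and $v'$ the vertex at its other end. Call vectors of $X_v$ and $X_{v'}$ \emph{linked} if $\alpha$ maps the one on its tail side to the one on its head side. The normal form of Lemma \ref{orbits} shows that $i'$ is the least $j$ such that the $j$-th member of $F_{v'}$ contains a vector linked to a vector of $F_i\setminus F_{i-1}$. The same holds for $i+1$.

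Passing along $\alpha$ turns the entry $t_m^\ve$ of an address into an entry $t_{m-1}^{\ve'}$, whose position is at most $2m-2<n$. All entries before that position are determined by $c$. So there is a sequence $\tilde c$, of length at most $n-2$, such that addresses beginning with $c\tau'$ pass to addresses beginning with $\tilde c\tau'$, for every $\tau'$. The space $X_{v'}^{\le\tilde c\tau}$ is a member of $F_{v'}$. By (a) it contains a vector linked to $\xi$. By (b) it contains no vector linked to one in $F_i\setminus F_{i-1}$. Hence $(i+1)'<i'$, which proves the claim.

Define $F'$ by replacing $F_i$ with $F_{i-1}+k\xi$. Let $s^\pm$ be the reflection exchanging $i$ and $i+1$ on $v^\pm$. Let $y$ be the diagram obtained by using $F'$ on $v^\ve$ and $F$ on all other sides. By Lemma \ref{orbits}(3) and the claim,
\[
w(F)=s^\ve*y,\qquad w(F')\le s^{-\ve}*y .
\]
So $w(F')\preceq w(F)$ by Lemma \ref{slide}. The flag $F'$ is still $(n-1)$-sorted, and $c_i,c_{i+1}$ have been exchanged. After finitely many such steps it is $n$-sorted.
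\end{proof}

\section{Degenerations and smoothings}

The closed sets $C_\gamma$ are described by matrix forms, whereas Theorem \ref{main} concerns diagrams of multicurves. In this section we pass from one to the other by means of the sets $D(w)$.

\subsection{Counting crossings}
A \emph{labelled} diagram is a diagram with a total order on the free points of each side, called their labelling. In a labelled diagram, free points $p<q$ also form a crossed pair if the label of $p$ is the smaller one, and $\cro$ includes these pairs. A simple reflection $s$ now changes $\cro$ by exactly one. Let $s*y$ be the one of $y,sy$ with smaller $\cro$, and $s\circ y$ the other. These operations commute with forgetting the labels. A labelling of the free ends of the graph of $\gamma$ labels all its diagrams and matrix forms.

\begin{lem}\label{count}
For each labelling of the graph of $\gamma$, there are a matrix form $w$ and a diagram $z$ of $\gamma$ with $\cro(w)-\cro(z)=\nu$. For a suitable labelling one can take $w=w_\gamma$.
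\end{lem}

\begin{proof}
Refine the addresses by attaching its label to the first entry $1$ in each direction. Define $w$ by ordering the points by refined address, and then by copy. Orient the bands, all copies of one band alike.

Let $p\ne q$ be points over $v$. If their refined addresses first differ at $t_m^\ve$, call $v^\ve$ the \emph{near side} of $\{p,q\}$. If they do not differ, then $p,q$ correspond on two copies of a band, and the near side is the one through which the oriented band leaves them. Define $z$ from $w$ by reversing the order of every pair on its near side only. This gives a total order on each side $v^\ve$. Namely, it is the lexicographic order with the comparison of the entries $t_j^\ve$ reversed, and with the copies reversed at points which the band leaves through $v^\ve$. The orders on $v^+$ and $v^-$ are opposite, so $z$ is a diagram of $\gamma$.

A pair is crossed in $w$ on its near side. For $m=1$ this is the definition. Otherwise its two chords lead to a pair $\{p',q'\}$. If $m$ is defined, the walks from $p',q'$ first differ at step $m-1$ going onwards, and not before step $m+1$ going back. So $p',q'$ are ordered like $p,q$, and their near side is not the side on which these chords arrive. The same is true for copies of a band.

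Thus the $\nu$ pairs, taken on their near sides, give $\nu$ distinct contributions to $\cro(w)$. These disappear in $z$, and nothing else changes.

Finally, label the free points by their order in $w_\gamma$. Suppose that the refined addresses of $p,q$ first differ in a label. Then $p,q$ run in parallel to two free points. In $w_\gamma$ both pairs are ordered by the first divergence in the opposite direction, or by copy if there is none. So they are ordered alike, and $w=w_\gamma$.
\end{proof}

\subsection{Two auxiliary varieties}
Let $\mathcal L$ be the set of labelled diagrams with a given number of chords for each arrow. It is one orbit of $W\times W$. It contains exactly one element $o_-$ in which all adjacent pairs are crossed, and exactly one element $o_+$ in which none is. In both, the points of one type form an interval on each side. The chords of an arrow preserve the order in $o_-$ and reverse it in $o_+$.

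Fix $o\in\{o_-,o_+\}$. Every $y\in\mathcal L$ can be moved to $o$ by simple reflections which change $\cro$ monotonically. So $\ell(y)=|\cro(y)-\cro(o)|$ is the least length of an element $g$ with $y=go$.

\begin{lem}\label{model}
There is a $\bG$-variety whose $\bB$-orbits $\Omega_y$ are indexed by $\mathcal L$, such that $\Omega_o$ is closed, $\dim\Omega_y=\dim\Omega_o+\ell(y)$, and $\bP_s\Omega_y=\Omega_y\cup\Omega_{sy}$.
\end{lem}

\begin{proof}
Let $\bP\supseteq\bB$ be the parabolic subgroup whose diagonal blocks are the intervals of $o$. Let $\theta$ be the automorphism of a general linear group given by the inverse transpose followed by reversing the basis. It preserves upper triangular matrices. Define $\bH\subseteq\bP$ by two conditions on the diagonal blocks. Those on free intervals are upper triangular. The blocks $g,g'$ on the tails and the heads of one arrow satisfy $g'=g$ if $o=o_-$, and $g'=\theta(g)$ if $o=o_+$.

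The permutation matrices in $\bH$ form the stabilizer of $o$. So for $y=go$ we can put $\Omega_y=\bB g\bH/\bH\subseteq\bG/\bH$. The fibre $\bP/\bH$ of $\bG/\bH\to\bG/\bP$ is a product of a general linear group for each arrow and a flag variety for each free interval. The $\bB$-orbits over a Schubert cell of $\bG/\bP$ correspond to the products of Bruhat cells in this fibre, and both dimensions and lengths add. This gives the parametrization, the dimensions and the closedness of $\Omega_o$.

For one of the two root subgroups $U$ belonging to $s$, the group $g\bH g^{-1}$ contains either $U$ or a diagonal subgroup of $U\times U'$, where $U'\subseteq\bB$ is a root subgroup on two other coordinates. The last assertion now follows from the computation in Lemma \ref{orbits}.
\end{proof}

We use the following result \cite[Section 3.1]{Br}. For a suitable regular cocharacter $\lambda$ of $G$, the closure of $\{(gB,\lambda(t)gB,t)\mid t\ne0\}$ in $(G/B)^2\times\mathbb A^1$ has fibre $\bigcup_u\ol{BuB/B}\times\ol{B^-uB/B}$ over $0$. Translating the second factor by $w_0$, we obtain an irreducible closed subvariety $\mathcal X\subseteq\bG/\bB\times\mathbb A^1$ dominating $\mathbb A^1$. Its fibre over $0$ is the union of the Schubert varieties of the elements $(u,w_0u)$, all of length $\nu$. Applying $\theta$ to the second factor gives the same statement for the elements $(u,uw_0)$.

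\begin{prop}\label{pure}
Let $w$ be a matrix form and $z$ a diagram of $\gamma$ such that $\cro(w)-\cro(z)=\nu$ for some labelling of the graph of $\gamma$.
\begin{itemize}
\item[(1)] Every element of $D(w)$ lies below a diagram of $\gamma$.
\item[(2)] If $z\in D(w')$, then $w'$ lies above a matrix form of $\gamma$.
\end{itemize}
\end{prop}

\begin{proof}
Write $z=(u_0,w_0u_0)w$ as labelled diagrams.

(1) Use Lemma \ref{model} with $o=o_-$, so that $\bP_s\ol{\Omega_y}=\ol{\Omega_{s*y}}$. The set
\[
\mathcal Y=\{(g\omega,t)\mid(g\bB,t)\in\mathcal X,\ \omega\in\ol{\Omega_w}\}\subseteq\bG/\bH\times\mathbb A^1
\]
is irreducible, and it is closed because $\bG/\bB$ is complete. Its fibre over $0$ is
\[
\bigcup_{u\in W}\ol{\Omega_{(u,w_0u)*w}} .
\]
By Krull's principal ideal theorem, all components of this fibre have the same dimension. The sets in the union have dimension at most $\dim\Omega_w+\nu$, and $u_0$ attains this bound. Whenever $u'$ attains it, each letter of a reduced word of $(u',w_0u')$ increases $\ell$, so $(u',w_0u')*w=(u',w_0u')w$. Consequently, for each $y=(u,w_0u)*w$ there is $y_1=(u',w_0u')w$ with $\Omega_y\subseteq\ol{\Omega_{y_1}}$.

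Write $y_1=s_1\cdots s_lo$ with $l=\ell(y_1)$. Then $\ol{\Omega_{y_1}}=\bP_{s_1}\cdots\bP_{s_l}\Omega_o$, so $y$ is obtained by applying a subword to $o$. Forget the labels. Lemma \ref{monotone} gives $y\le s_1*\cdots*s_l*o=y_1$, and $y_1$ is a diagram of $\gamma$.

(2) Repeat the argument with $o=o_+$, with $z$ in place of $w$, and with the elements $(u,uw_0)$. The operation which increases $\ell$ is now $\circ$, and the bound is attained because $w=(u_0^{-1},u_0^{-1}w_0)z$. We find that for every $u$ there is $u'$ with
\[
(u,uw_0)\circ z\ \ge\ (u',u'w_0)z .
\]
The right hand side is a matrix form of $\gamma$ by \eqref{forms}. If $z\in D(w')$, then $w'\ge(u,uw_0)\circ z$ for some $u$ by \eqref{adjoint}.
\end{proof}

\subsection{The closure order}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $Z_\delta$ meets $C_\gamma$. By Proposition \ref{closure} it meets some $O_w$ with $w\le w_\gamma$. Proposition \ref{sort} gives
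\begin{equation}\label{incl}
Z_\delta\subseteq C_\delta\subseteq C_\gamma,\qquad D(w_\delta)\subseteq D(w_\gamma).
\end{equation}
So every diagram of $\delta$ belongs to $D(w_\gamma)$. By Lemma \ref{count} and Proposition \ref{pure}(1), it lies below a diagram of $\gamma$. Thus condition (3) holds.

If $C_\delta=C_\gamma$, this applies in both directions. A maximal element among the diagrams of $\gamma$ and of $\delta$ is then a diagram of both, so $\gamma=\delta$. Together with \eqref{incl}, this shows that $Z_\gamma$ is the complement in $C_\gamma$ of the finitely many closed sets $C_\delta\subsetneq C_\gamma$. Hence $Z_\gamma$ is irreducible and locally closed, and $\ol{Z_\gamma}=C_\gamma$. We have proved that (1) and (2) are equivalent and imply (3), and (3) implies (4).

Assume (4), and let $z$ be a minimal diagram of $\delta$ lying below a diagram of $\gamma$. Then $z\in D(w_\gamma)$. Label the graph of $\delta$ so that no two free points of $z$ are crossed. Then $z$ also minimizes $\cro$ among the labelled diagrams of $\delta$. Lemma \ref{count} therefore gives a matrix form $w$ of $\delta$ with $\cro(w)-\cro(z)\ge\nu$. Equality holds, since $w$ and $z$ differ by an element of length $\nu$. By Proposition \ref{pure}(2), applied to $\delta$, there is a matrix form $y$ of $\delta$ with $y\le w_\gamma$. The point $x_y$ lies in $Z_\delta\cap C_\gamma$, which gives (1).
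\end{proof}

\begin{example}\label{kronecker}
Take the annulus with one marked point on each boundary component, so that $J$ is the Kronecker algebra. Let $b$ be the core curve, and let $\delta_n$ be the curve of the module $(1,x)$, where $x$ is a nilpotent Jordan block of size $n\ge2$. Smoothing a self-crossing of this spiral splits off one turn and gives $\gamma=\delta_{n-1}+b$. The inclusion $Z_{\delta_n}\subseteq\ol{Z_\gamma}$ corresponds to moving one eigenvalue of $x$ away from $0$. No single module in $Z_\gamma$ degenerates to $\delta_n$, because the determinant of the pencil stays in one line of polynomials on an orbit closure. So the band parameters in Theorem \ref{main} must be allowed to vary.
\end{example}

\section{Degenerations and homomorphisms}

We finally prove Theorem \ref{hom}. The Hom-dimensions of our two modules will differ by one on almost every string module. A degeneration would realize this difference by a functor, and strings with two identical ends will rule that out.

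\begin{proof}[Proof of Theorem \ref{hom}]
For an arrow $\alpha:v\to v'$, let $P_\alpha$ be the indecomposable projective module at $v$, and let $N_\alpha$ be its quotient by the submodule generated by $\alpha$. Then $\rk X_\alpha=\dim\Hom(P_\alpha,X)-\dim\Hom(N_\alpha,X)$. With $DJ=\Hom_k(J,k)$, put
\[
L=DJ\oplus\bigoplus_\alpha P_\alpha,\qquad N=J\oplus DJ/\soc DJ\oplus\bigoplus_\alpha N_\alpha .
\]
These are direct sums of string modules. The number $\dim X-\sum_\alpha\rk X_\alpha$ counts the string summands of $X$. The number $\dim\Hom(DJ,X)-\dim\Hom(DJ/\soc DJ,X)$ counts its indecomposable injective summands, which are strings. Hence
\[
h(X)=\dim\Hom(N,X)-\dim\Hom(L,X)
\]
is the number of non-injective string summands of $X$. So $h\ge0$. As $h$ vanishes on injective modules, $L$ and $N$ have the same dimension vector.

Suppose that $L\oplus U$ degenerates to $N\oplus U$. By Zwara's theorem \cite{Z2}, there is an exact sequence $0\to N\oplus U\to L\oplus U\oplus U'\to U'\to0$ for some module $U'$. The cokernel $\Phi$ of
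\[
\Hom(L\oplus U\oplus U',-)\longrightarrow\Hom(N\oplus U,-)
\]
is then a functor with $\dim\Phi(X)=h(X)$ for all $X$.

\smallskip
\emph{Step 1: a band and a returning string.}
Strings of $J$ correspond to non-backtracking walks in the dual graph of $\Gamma$. This graph is homotopy equivalent to $S$, so its first Betti number is at least two. Delete leaves until none is left. The remaining graph is connected and is not a cycle, so any two of its oriented edges are joined by a non-backtracking walk. It has a trivalent vertex $\Delta$, which is an internal triangle with arrows $\alpha:1\to2$, $\beta:2\to3$ and $\eta:3\to1$. Hence there is a band $b$ containing $\alpha$. There is also a non-trivial string $c$ both of whose ends lie over $3$ and are free on the side of $\Delta$.

Put a copy of $k[t]$ at each point of $b$. Let one chosen edge over $\alpha$ act by $t$, and all other edges by $1$. This defines a $J$-$k[t]$-bimodule $E$. For $\lambda\ne0$, the module $E\otimes k[t]/(t-\lambda)$ is a band module. For $V_n=k[t]/(t^n)$, the module $Y_n=E\otimes V_n$ is a string module made of layers $t^0,\dots,t^{n-1}$. It has one end over $2$ in the first layer and one end over $1$ in the last layer, both free on the side of $\Delta$. For $n<m$, let $\iota:Y_n\to Y_m$ be multiplication by $t^{m-n}$, and let $\pi:Y_m\to Y_n$ be the projection.

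\smallskip
\emph{Step 2: $\Phi(\iota)=0$ and $\Phi(\pi)=0$.}
Join the ends over $2$ of two copies of $Y_m$ to the two ends of $c$, by edges over $\beta$. This gives a string module $X$ with quotient $Y_m\oplus Y_m$. The image of $\iota$ avoids the first layer, so $\iota\oplus\iota$ factors through $X$. Therefore
\[
2\rk\Phi(\iota)\le\dim\Phi(X)\le1 .
\]
Similarly, join the ends of $c$ to the ends over $1$ of two copies of $Y_m$, by edges over $\eta$. This gives a string module containing $Y_m\oplus Y_m$. Since $\pi$ kills the last layer, $\pi\oplus\pi$ extends to this module. So $2\rk\Phi(\pi)\le1$.

\smallskip
\emph{Step 3: $\Phi(Y_m)=0$ for large $m$.}
The bimodule $E$ is free of finite rank over $k[t]$. By adjunction, there is a map $f:C\to C'$ of finitely generated $k[t]$-modules such that $\Phi(E\otimes V)$ is naturally the cokernel of $\Hom(f,V)$. Since $\Phi$ vanishes on band modules, $f$ is injective modulo $t-\lambda$ for all $\lambda\ne0$. So $f\otimes k(t)$ is injective. Localize at $(t)$, and put $R=k[t]_{(t)}$. Choose $a\ge1$ such that $t^a$ kills the cokernel of $\Hom(f,R)$ and the torsion of $C$ and $C'$.

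Let $m>2a$ and $\varphi:C\to V_m$. As $\Phi(\pi)=0$, the reduction of $\varphi$ modulo $t^{2a}$ equals $\psi f$ for some $\psi:C'\to V_{2a}$. Modulo $t^a$, the map $\psi$ kills the torsion of $C'$, so it lifts to a map $C'\to R$. Subtracting the composite of this lift with $f$, we may assume that $\varphi$ takes values in $t^aV_m$, without changing its class in $\Phi(Y_m)$.

Split $C$ into a free part and a torsion part, and write $\varphi=\varphi_1+\varphi_2$ accordingly. The map $\varphi_1$ is the reduction of an element of $t^a\Hom(C,R)$, so it factors through $f$. The map $\varphi_2$ factors through $V_a\subseteq V_m$, so its class vanishes because $\Phi(\iota)=0$. Hence $\Phi(Y_m)=0$.

For large $m$ the string module $Y_m$ is not injective, so $h(Y_m)=1$. This is a contradiction.
\end{proof}

\end{document}
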